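\documentclass[11pt]{article}
\usepackage[authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\let\hat\widehat
\let\tilde\widetilde
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\diag{\mathrm{diag}}
\def\op{\mathrm{op}}
\def\eps{\epsilon}

\begin{document}

\title{Nonnormal Errors and the Price of Model Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Methods for inference after model selection are designed for normal errors, and
\citet{trtw2018} asked whether they remain valid for other errors. We show that
nonnormality makes the problem easier. Consider a linear model with $d$
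predictors and $n$ i.i.d.\ errors from an unknown smooth density. Let a submodel
be chosen by any rule, disclosed or not, that sees the response through $X^TY$
and $Y^TY$. For $d=o(\sqrt n)$, we give a closed-form interval for a selected
coefficient that is asymptotically valid conditionally on everything the rule has
seen. The guarantee is uniform over coefficients, rules, and a nonparametric class
of errors, and the selection uses the full data with no randomization. The length
can be brought arbitrarily close to $(\sigma^2I-1)^{-1/2}$ times that of the
interval that ignores selection, where $\sigma^2$ and $I$ are the variance and
Fisher information of the errors. This factor does not depend on $d$, is infinite
only for normal errors, and equals one for Laplace errors. We prove that it is
minimax optimal as $d\to\infty$, even for one step of forward stepwise regression.
Finally, a higher-order construction keeps the factor bounded for $d$ as large as
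$n^{1-\eta}$, for any $\eta>0$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

There are three established ways to obtain a valid confidence interval for a
coefficient in a selected regression model, and each has a cost. One can condition
on the selection event, as with the truncated Gaussian (TG) statistic of
\citet{lee2016} and \citet{ttlt2016}. This needs an explicit description of the
event, and the intervals can have infinite expected length \citep{kl2021}. One can
cover all candidate coefficients simultaneously \citep{berk2013}. This allows any
selection rule, but it lengthens the intervals by a factor of order
$\sqrt{\log d}$ for orthogonal designs and up to $\sqrt d$ in general. Or one can
split the data or add noise before selecting \citep{fithian2014,tt2018}, which
changes the model that is selected.

Throughout, we observe a response $Y\in\R^n$ and a fixed predictor matrix
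$X\in\R^{n\times d}$, with
\begin{equation}
\label{eq:model}
Y_i=\theta_i+\eps_i,\qquad i=1,\ldots,n,
\end{equation}
where the errors are i.i.d.\ with mean zero, variance $\sigma^2$, and density $f$.
\citet{trtw2018} studied the TG statistic for nonnormal $f$. They observed that
forward stepwise regression (FS), least angle regression (LAR), and the lasso use
the data only through the {\it master statistic} $(X^TX,X^TY)$. For fixed $d$ this
is asymptotically normal, so the TG statistic behaves as it would under normal
errors. They also showed that this can fail when $d$ grows.

In that analysis, the best possible outcome is to recover the normal theory,
together with its costs. We ask what the best intervals are when the errors are
not normal, and find that they are much shorter. The master statistic is then not
sufficient. A rule that looks only at it leaves part of the information in the data
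unused, and that part can serve as a holdout sample.

\subsection{Leftover information}
\label{sec:leftover}

Suppose for the moment that $d$ is fixed, $\theta=X\beta$, and the errors are
Laplace. The least absolute deviations estimator $\hat\beta_{\rm LAD}$ is
efficient, and the least squares estimator $\hat\beta_{\rm LS}$ has twice its
asymptotic variance. An efficient estimator is asymptotically uncorrelated with its
difference from any other regular estimator \citep{hausman1978}. It follows that
\[
2\hat\beta_{\rm LAD}-\hat\beta_{\rm LS}
\]
is asymptotically {\it independent} of $\hat\beta_{\rm LS}$ and has the {\it same}
limiting distribution. After selecting a model with $\hat\beta_{\rm LS}$, we still
have the equivalent of a second data set of size $n$.

For a general density, write $\psi=-f'/f$ for the score and $I=\E\psi(\eps_1)^2$
for the Fisher information. Least squares uses information $1/\sigma^2$, and what
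remains is
\begin{equation}
\label{eq:J}
J=I-\frac1{\sigma^2}=\E\Big(\psi(\eps_1)-\frac{\eps_1}{\sigma^2}\Big)^2 .
\end{equation}
This is zero only when $f$ is normal.

Two things stand between this calculation and a method. The density $f$ is
unknown. Also, when $d$ grows, a selection rule can bias the least squares estimate
by $\sqrt d$ standard errors, and it can exploit nonlinear dependence between
statistics that are uncorrelated. We therefore need a central limit theorem that
holds conditionally on the exact value of $X^TY$, in all directions at once.

\subsection{Summary of main results}

\begin{enumerate}
\item We construct a pivot from the least squares residuals. It requires no
  knowledge of $f$, of $\sigma^2$, or of the selection rule. It is asymptotically
  standard normal conditionally on $(X^TY,Y^TY)$, uniformly over all coefficient
  vectors, all rules, and a nonparametric class of errors. For balanced designs
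  this holds whenever $d=o(\sqrt n)$ (Theorem \ref{thm:pivot} in Section
  \ref{sec:asymptotics}).

\item With a data-driven tuning, the resulting interval is longer than the naive
  least squares interval by a factor arbitrarily close to $(\sigma^2I-1)^{-1/2}$
  (Theorem \ref{thm:length} in Section \ref{sec:asymptotics}).

\item No method achieves a smaller factor as $d\to\infty$. This is so even if $f$
  is known, the rule is known to be one step of FS, and only unconditional coverage
  is required (Theorem \ref{thm:lower} in Section \ref{sec:lower}). Thus
  $(\sigma^2I-1)^{-1/2}$ is the exact minimax price of selection.

\item The price remains bounded for $d$ as large as $n^{1-\eta}$, provided that the
  errors have all moments and $\log f$ is not a polynomial (Theorem
  \ref{thm:highdim} in Section \ref{sec:highdim}).
\end{enumerate}

Our assumptions are stronger than those of \citet{trtw2018} in two respects. The
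errors must have a smooth density, and $\theta$ must lie in, or close to, the span
of the {\it full} set of predictors. The selected submodel may be arbitrarily wrong.

\subsection{Related work}

\citet{trtw2018} and \citet{tt2017} extend the TG statistic to nonnormal errors,
and \citet{bachoc2020} do the same for simultaneous intervals. These methods
inherit the lengths of their normal counterparts. \citet{ota2026} shows that in
proportional dimensions a typical TG interval after the lasso is of order $\sqrt n$
times longer than the naive one. The intervals of \citet{mccloskey2024},
\citet{zrnic2024}, and \citet{shi2026} improve on simultaneous intervals for
favorable data. For normal errors, however, no method has a bounded worst-case
price as $d\to\infty$; this is the case $J=0$ of Theorem \ref{thm:lower}. To our
knowledge, it has not been shown before that the price is bounded for other errors.

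The notion of leftover information is due to \citet{fithian2014}. \citet{tt2018},
\citet{rasines2023}, and \citet{perry2026} create it by adding noise before
selection. The decomposition in Section \ref{sec:leftover} has the same form as
that of \citet{rasines2023}, with the inefficiency of least squares in place of the
added noise. Our tuning step is a version of adaptive estimation by moment
conditions \citep{bickel1982,newey1988}. \citet{mackey2018} found a different
problem, treatment effect estimation, in which normal noise is the one hard case.
The estimator in Section \ref{sec:highdim} uses Taylor expansions with independent
pilot estimates, as in \citet{koltchinskii2023}. We do not estimate the
distribution of a post-selection estimator, so there is no conflict with
\citet{leeb2006}.

\subsection{Notation}

We assume that $X$ has rank $d<n$ and that its column space $\cV$ contains the
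constant vector $\one$. Let $P$ be the orthogonal projection onto $\cV$, and let
$\ell_i=P_{ii}$ be the leverages. Let $r=Y-PY$ be the residuals from the full model,
and put $\theta^\perp=\theta-P\theta$. We call a design {\it balanced} if
$\max_i\ell_i=O(d/n)$. Functions on $\R$ act on vectors componentwise, and $\circ$
denotes the componentwise product. The norm $\|\cdot\|$ is Euclidean, $\Phi$ is the
standard normal distribution function, and $z_\alpha=\Phi^{-1}(1-\alpha/2)$. We
abbreviate $\E g(\eps_1)$ to $\E g$. The dependence of $X$, $d$, and $\theta$ on $n$
is suppressed.

\section{Selection through the master statistic}
\label{sec:selection}

Let $U$ be any source of randomness independent of $Y$, and define
\[
\cF=\sigma(X^TY,\;Y^TY,\;U).
\]
A {\it selected contrast} is an $\cF$-measurable unit vector $v\in\cV$ with
$v^T\one=0$. The target of inference is $v^T\theta$. In the main example, an
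$\cF$-measurable rule picks a set $A$ of variables that includes the intercept, and
a variable in $A$ other than the intercept, say the $j$th. Then
\[
v\propto X_A(X_A^TX_A)^{-1}e_j,
\]
and $v^T\theta$ is the normalized coefficient of that variable in the projection of
$\theta$ onto $X_A$. This is the target used by \citet{berk2013} and
\citet{trtw2018}. The naive interval for it is $v^TY\pm z_\alpha\sigma$.

The definition covers FS, LAR, and the lasso, by Lemma 3 of \citet{trtw2018}. It
also covers best subset selection, AIC, BIC, stopping rules based on $F$ tests, and
an analyst who reads regression tables for many submodels and chooses one
informally. Cross-validation with $K$ folds is covered if we enlarge $X$ by its
products with the fold indicators, which gives at most $Kd$ columns. Rules that
inspect individual residuals are not covered.

We seek an interval $C_\alpha$ for which
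\begin{equation}
\label{eq:goal}
\E\,\big|\P(v^T\theta\in C_\alpha\mid\cF)-(1-\alpha)\big|\to0 .
\end{equation}
This implies unconditional coverage, and coverage conditional on any selection
event whose probability is bounded away from zero. It also says that the error in
conditional coverage is small on average over the selected models, however many
there are. By letting $U$ pick one of the selected variables at random, we see
further that the expected fraction of reported intervals that miss tends to
$\alpha$.

\section{The residual pivot}
\label{sec:pivot}

Fix a twice continuously differentiable function $\varphi$ with
$|\varphi|,|\varphi'|,|\varphi''|\le1$, such as $\tanh$. Define
\begin{equation}
\label{eq:h}
b=\frac{\E[\eps_1\varphi(\eps_1)]}{\sigma^2},\qquad
h(x)=\varphi(x)-\E\varphi-bx,\qquad s^2=\E h^2,\qquad D=\E\varphi'-b .
\end{equation}
Thus $h(\eps_1)$ is the part of $\varphi(\eps_1)$ that is uncorrelated with
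$\eps_1$, and $D$ measures the failure of Stein's identity for the normal
distribution. A Taylor expansion suggests that
\[
v^T\varphi(r)\approx v^T\varphi(\eps)-(\E\varphi')\,v^T\eps=v^Th(\eps)-D\,v^T\eps .
\]
When $D\ne0$, the residuals therefore give a noisy measurement of the least squares
error $v^T\eps$, including whatever bias the selection has put into it.

Write $\langle g\rangle=\frac1n\sum_i g(r_i)$, and estimate $D$ and $s^2$ by
\begin{equation}
\label{eq:Dhat}
\hat D=\langle\varphi'\rangle-\frac{\langle x\varphi\rangle}{\langle x^2\rangle},
\qquad
\hat s^2=\langle\varphi^2\rangle-\langle\varphi\rangle^2
-\frac{\langle x\varphi\rangle^2}{\langle x^2\rangle}.
\end{equation}
The {\it residual pivot} for the hypothesis $v^T\theta=\mu$ is
\begin{equation}
\label{eq:pivot}
T(\mu)=\frac{v^T\varphi(r)+\hat D\,(v^TY-\mu)}{\hat s},
\end{equation}
taken to be zero if a denominator vanishes. Let
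$C_\alpha=\{\mu:|T(\mu)|\le z_\alpha\}$. When $\hat D$ and $\hat s$ are nonzero,
\begin{equation}
\label{eq:interval}
C_\alpha=\bigg[\,v^TY+\frac{v^T\varphi(r)}{\hat D}\;\pm\;
z_\alpha\frac{\hat s}{|\hat D|}\,\bigg].
\end{equation}
In other words, we fit the selected model to the adjusted response
$Y+\varphi(r)/\hat D$, and report the usual intervals with $\hat s/|\hat D|$ in place
of $\sigma$.

\section{Asymptotic theory}
\label{sec:asymptotics}

\subsection{A nonparametric family of distributions}

Let $f$ be a positive, absolutely continuous density on $\R$ with mean zero, and let
\[
\tau(x)=\frac1{f(x)}\int_x^\infty yf(y)\,dy
\]
be its Stein kernel. We call $f$ {\it regular} if $\E\eps_1^4+\E\psi^4+\E\tau^4$ is
finite. Examples are the normal, Laplace, logistic, and skew normal densities, and
the $t$ densities with more than eight degrees of freedom. For $B\ge1$, define
\[
\cE(B)=\big\{f\text{ regular}:\ \E\eps_1^4+\E\psi^4+\E\tau^4\le B,\ \ s^2\ge1/B\big\}.
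\]
The design and the mean enter only through
\begin{equation}
\label{eq:Delta}
\Delta=\bigg(\sum_{i=1}^n\ell_i^2+\sum_{i=1}^n(\theta_i^\perp)^4\bigg)^{1/4}.
\end{equation}
For a balanced design, $\Delta\to0$ if $d=o(\sqrt n)$ and the full model is wrong by
$o(n^{-1/4})$ at each observation. There is no condition on the size of the
coefficients or on the correlations among the predictors.

\subsection{Uniform convergence results}

The following conditional central limit theorem is the main step. All proofs are in
the appendix.

\begin{lemma}
\label{lem:clt}
There is a constant $C$, depending only on $B$, such that for every design, every
$\theta\in\R^n$, every $f\in\cE(B)$, and every selected contrast $v$,
\[
\E\sup_{x\in\R}\big|\P(v^Th(\eps)/s\le x\mid\cF)-\Phi(x)\big|\le C\Delta .
\]
\end{lemma}

The proof integrates by parts along a vector field that is tangent to the level sets
of $(X^TY,Y^TY)$. Every selection rule is constant on these sets, so its form never
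enters the calculation.

\begin{theorem}
\label{thm:pivot}
There is a constant $C$, depending only on $B$, such that for every design, every
$\theta\in\R^n$, every $f\in\cE(B)$, and every selected contrast $v$,
\[
\E\sup_{x\in\R}\big|\P(T(v^T\theta)\le x\mid\cF)-\Phi(x)\big|\le C\Delta .
\]
Consequently,
\[
\E\sup_{\alpha\in(0,1)}\big|\P(v^T\theta\in C_\alpha\mid\cF)-(1-\alpha)\big|
\le2C\Delta .
\]
\end{theorem}

\begin{remark}
The theorem does not assume that $D\ne0$. Coverage is uniform over a class that may
contain the normal density and densities arbitrarily close to it. For such errors
$\hat D$ is small and the interval is long. To guard against this, one may split
$\alpha$ and intersect $C_\alpha$ with a simultaneous interval, which preserves
unconditional coverage.
\end{remark}

\subsection{The length of the intervals}
\label{sec:length}

If $\Delta\to0$ and $D\ne0$, the half-length of \eqref{eq:interval} tends to
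$z_\alpha s/|D|$. Integration by parts gives
\begin{equation}
\label{eq:DJ}
D=\E[h\tilde\psi],\qquad\text{where }\ \tilde\psi(x)=\psi(x)-x/\sigma^2 .
\end{equation}
Hence $s/|D|\ge J^{-1/2}$, with equality when $h\propto\tilde\psi$.

We can approach this bound without knowing $f$. Let $\varphi_1,\varphi_2,\ldots$
list the functions $\cos(ax)$ and $\sin(ax)$ for positive rational $a$, and fix $q$.
Let $\hat D_{(q)}\in\R^q$ collect the values of $\hat D$ for
$\varphi_1,\ldots,\varphi_q$, and define
\[
\hat\Sigma_{jk}=\langle\varphi_j\varphi_k\rangle
-\langle\varphi_j\rangle\langle\varphi_k\rangle
-\frac{\langle x\varphi_j\rangle\langle x\varphi_k\rangle}{\langle x^2\rangle},
\qquad \hat\gamma=\hat\Sigma^{-1}\hat D_{(q)} .
\]
Let $C_{\alpha,q}$ be the interval \eqref{eq:interval} computed with
$\varphi=\sum_{j\le q}\hat\gamma_j\varphi_j$.

\begin{theorem}
\label{thm:length}
Let $f$ be regular and not normal. There are numbers $J_q\uparrow J>0$ with the
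following property. Fix $q$ with $J_q>0$, and take any sequence of designs, means,
and selected contrasts with $\Delta\to0$. Then $C_{\alpha,q}$ satisfies
\eqref{eq:goal}, and its half-length converges in probability to
$z_\alpha J_q^{-1/2}$.
\end{theorem}

\section{A matching lower bound}
\label{sec:lower}

The intervals above guard against every rule at once, conditionally, with $f$
unknown. One might expect to do better with less ambition. The next result shows
that, in the worst case over $\theta$, one cannot.

\begin{theorem}
\label{thm:lower}
Let $f$ be regular, possibly normal. Suppose the columns of $X$ are $\one$ and
orthonormal vectors $X_1,\ldots,X_{d-1}$ orthogonal to $\one$, with $d\to\infty$ and
$\max_i\ell_i\to0$. Let $\hat\jmath$ maximize $|X_j^TY|$, so that it is the first
variable chosen by FS, LAR, or the lasso. Then for every $w>0$ and every sequence of
estimators $\hat\mu$, which may depend on $f$,
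\[
\limsup_{n\to\infty}\;\inf_{\theta\in\cV}\;
\P\big(|\hat\mu-X_{\hat\jmath}^T\theta|\le w\big)\le2\Phi(w\sqrt J)-1 .
\]
\end{theorem}

Suppose that an interval has asymptotic coverage at least $1-\alpha$, and half-length
at most $w$ with probability tending to one, both uniformly over $\theta\in\cV$.
Applying the theorem to its midpoint gives $w\ge z_\alpha J^{-1/2}$. Together with
Theorem \ref{thm:length}, this shows that when $d\to\infty$ and $\Delta\to0$, the
minimax ratio of valid length to naive length is
\begin{equation}
\label{eq:price}
\kappa(f)=\frac1{\sigma\sqrt J}=\frac1{\sqrt{\sigma^2I-1}} .
\end{equation}
It is the same for a single step of FS on an orthogonal design as for an undisclosed
search through all submodels.

\section{Examples}
\label{sec:examples}

The price \eqref{eq:price} does not depend on the scale of the errors. Table
\ref{tab:price} gives its value for several densities, each centered to have mean
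zero.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Error density & $\sigma^2I$ & $\kappa(f)$\\
\hline
Asymmetric Laplace, rates in ratio $2:1$ & $5/2$ & $0.82$\\
Laplace & $2$ & $1$\\
Hyperbolic secant & $\pi^2/8$ & $2.07$\\
Logistic & $\pi^2/9$ & $3.22$\\
$t$ with 10 degrees of freedom & $55/52$ & $4.16$\\
Normal & $1$ & $\infty$\\
\hline
\end{tabular}
\caption{\it\small The minimax ratio of valid length to naive length.}
\label{tab:price}
\end{table}

For comparison, splitting the sample in half gives a ratio of about $\sqrt2$, and
selects the model with half of the data. Scheff\'e's $95\%$ intervals have ratio
$5.7$ with $100$ predictors, and this grows like $\sqrt d$. When $\sigma^2I>2$, the
valid interval is shorter than the naive one.

\section{A positive result in high dimensions}
\label{sec:highdim}

Theorem \ref{thm:pivot} stops at $d=o(\sqrt n)$ because it neglects quadratic terms,
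both in the dependence between $h(\eps)$ and $X^T\eps$ and in the expansion of
$\varphi(r)$. Here we remove these terms to any fixed order. Assume that
$\theta\in\cV$ and
\begin{equation}
\label{eq:lev}
\max_i\ell_i\le n^{-\eta}
\end{equation}
for a fixed $\eta\in(0,1)$. For balanced designs this allows $d$ of order
$n^{1-\eta}$. Put $m=\lceil2/\eta\rceil$ and
\[
J^{(m)}=\min_{\deg p\le m}\E(\psi-p)^2,
\]
where $p$ ranges over polynomials. This is positive unless $\log f$ is a polynomial
of degree at most $m+1$. With $m=1$ the same formula gives $J$.

The selection still uses all of the data. For the inference step only, we divide the
observations into a bounded number of folds. One main fold holds all but a fraction
$O(1/\log n)$ of them. The partition depends only on $X$, and is specified in
Appendix \ref{app:highdim}. For a fold $F$, let $X_{(F)}$ denote the corresponding
rows of $X$, and write
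\[
L_Fy=X(X_{(F)}^TX_{(F)})^{-1}X_{(F)}^Ty_F
\]
for the least squares fit from that fold. Given estimates
$\hat\theta_0,\ldots,\hat\theta_m$ of $\theta$ and a smooth function $g$, define the
vector $\cT g$ by
\begin{equation}
\label{eq:taylor}
(\cT g)_i=\sum_{j=0}^m\frac{g^{(j)}(Y_i-\hat\theta_{0,i})}{j!}
\prod_{k=1}^j(\hat\theta_{0,i}-\hat\theta_{k,i}).
\end{equation}
This is a Taylor expansion of $g(\eps_i)$ in which each factor uses a different
estimate of $\theta$. The procedure has two stages, and no fold is used twice.

\begin{itemize}
\item {\it Calibration.} Let $\varphi_0=1$, and let $\varphi_1,\ldots,\varphi_q$ be
  as in Section \ref{sec:length}. In this section, $h=\sum_{j=0}^q\gamma_j\varphi_j$
  denotes the function in their span that minimizes $\E h^2$ subject to
  \begin{equation}
  \label{eq:constraints}
  \E h'=1,\qquad\E[h(\eps_1)\eps_1^l]=0,\quad l=0,\ldots,m .
  \end{equation}
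  This quadratic program involves finitely many expectations $\E g$. Estimate each
  of them by the average of $\cT g$ over one fold, with
  $\hat\theta_0,\ldots,\hat\theta_m$ the least squares fits from $m+1$ other folds.
  Let $\hat h=\sum_j\hat\gamma_j\varphi_j$ solve the estimated program, and let
  $\hat s^2$ be its value.

\item {\it Recursion.} An estimator of level $0$ is a fit $L_FY$ from one fold. An
  estimator of level $t\ge1$ is
  \begin{equation}
  \label{eq:recursion}
  \hat\theta_1+L_F\cT\hat h,
  \end{equation}
  where $\hat\theta_0$ has level $0$ and $\hat\theta_1,\ldots,\hat\theta_m$ have level
  $t-1$. These are built from disjoint collections of folds, none containing $F$.
  The final estimator $\hat\theta$ has level $m$, and uses the main fold in its last
  step.
\end{itemize}

\begin{theorem}
\label{thm:highdim}
Let $f$ be regular, with all moments finite and $J^{(m)}>0$. There are numbers
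$s_q^2\downarrow1/J^{(m)}$ such that the following holds for each sufficiently large
fixed $q$. Take any sequence of designs satisfying \eqref{eq:lev}, means
$\theta\in\cV$, and selected contrasts $v$ that depend only on $(X^TY,U)$. Then
$\hat s\to s_q$ in probability, and
\[
\E\sup_{x\in\R}\Big|\P\Big(v^T(\hat\theta-\theta)/\hat s\le x\;\Big|\;X^TY,U\Big)
-\Phi(x)\Big|\to0 .
\]
\end{theorem}

The interval $v^T\hat\theta\pm z_\alpha\hat s$ thus has asymptotic conditional
coverage $1-\alpha$ and bounded length. Some restriction on $d$ is unavoidable: if
$X$ has rank $n$, then $X^TY$ determines $Y$ and no information is left.

\section{Discussion}

For selection based on least squares quantities, normal errors are the worst case.
Among regular densities, they are the only ones for which such selection can use up
all the information in the data. For every other regular density, valid intervals
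cost a constant factor, which we have identified exactly for $d=o(\sqrt n)$. The
selection event need not be described or even known.

The gain comes from the assumption that the errors around the full model are
independent and identically distributed. Our results say nothing about
heteroskedastic errors or a badly misspecified full model. They are also asymptotic:
we have not evaluated the constant in Theorem \ref{thm:pivot} or studied small
samples. The estimator of Section \ref{sec:highdim} needs very many folds when $\eta$
is small, and is meant to show what is possible.

Three questions remain open. We do not know whether the constant $J$, in place of
$J^{(m)}$, can be attained beyond $d=\sqrt n$. We do not know whether the price stays
bounded when $d/n$ tends to a constant below one. Finally, when $d>n$ an arbitrary
rule leaves no information, but a few steps of FS or a sparse lasso fit should still
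leave most of $J$.

\appendix
\section{Appendix}

\subsection{Preliminary bounds}
\label{app:prelim}

In Appendices \ref{app:prelim}--\ref{app:pivot}, $f\in\cE(B)$, and $c,C$ denote
positive constants that depend only on $B$. We may assume $\Delta\le1$.

Integration by parts gives $\E g'=\E[g\psi]$ for Lipschitz $g$. In particular
$\E\psi=0$ and $\E[\eps_1\psi(\eps_1)]=1$, which yields \eqref{eq:J} and
\eqref{eq:DJ}. Also $\sigma^2\ge1/I\ge c$, so the function $h$ in \eqref{eq:h}
satisfies $|h'|\le C$. Define
\[
\omega(x)=\frac1{f(x)}\int_x^\infty h(y)f(y)\,dy .
\]
Then $f(x)\omega(x)$ is the covariance of $h(\eps_1)$ with $1\{\eps_1>x\}$, and
$f(x)\tau(x)$ is the covariance of $\eps_1$ with the same indicator. The functions
$Cx\pm h(x)$ are increasing, so $|\omega|\le C\tau$. By Fubini's theorem,
$\E[\omega g']=\E[hg]$ for Lipschitz $g$. Differentiating $f\omega$, and taking
$g(x)=x$ and $g=h$, we obtain
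\begin{equation}
\label{eq:omega}
\psi\omega-\omega'=h,\qquad\E\omega=0,\qquad\E[\omega h']=s^2,\qquad
\E\omega^4+\E(\omega')^2\le C .
\end{equation}

Put $\delta=\eps-r=P\eps-\theta^\perp$. For every unit vector $v\in\cV$,
\begin{equation}
\label{eq:basic}
\max_i|v_i|\le\Delta,\qquad1\le d\le\sqrt n\,\Delta^2,\qquad
\E\|\delta\|_4^4\le C\Delta^4,\qquad\E\|\delta\|^4\le Cn\Delta^4 .
\end{equation}
These follow from $v_i^2\le\ell_i$, $d=\sum_i\ell_i$, $\E(P\eps)_i^4\le C\ell_i^2$,
and the Cauchy--Schwarz inequality.

\begin{lemma}
\label{lem:moments}
Let $(\xi_i,\zeta_i)$ be i.i.d.\ pairs with mean zero and finite variances, and put
$y_i=\xi_i\sum_{j\ne i}P_{ij}\zeta_j$. Then
\[
\E\|P\xi\|^2=d\,\E\xi_1^2,\qquad
\E\|P\,\diag(\xi)P\|_\op^2\le\Delta^4\,\E\xi_1^2,\qquad
\E\|Py\|^2\le2\Delta^4\,\E\xi_1^2\,\E\zeta_1^2 .
\]
\end{lemma}

\begin{proof}
The first claim is immediate. For the second, the squared Frobenius norm has
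expectation $\E\xi_1^2\sum_i\ell_i^2$. For the third,
$\E y_i^2\le\ell_i\,\E\xi_1^2\,\E\zeta_1^2$, and
$\E y_iy_j=P_{ij}^2(\E\xi_1\zeta_1)^2$ for $i\ne j$. Hence
\[
\E\|Py\|^2\le\E\xi_1^2\,\E\zeta_1^2\,\Big(\sum_i\ell_i^2+\sum_{i,j}|P_{ij}|^3\Big).
\]
Since $|P_{ij}|\le(\ell_i+\ell_j)/2$ and $\sum_jP_{ij}^2=\ell_i$, the last sum is at
most $\sum_i\ell_i^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:clt}}

For fixed $\theta$, conditioning on $(X^TY,Y^TY)$ is the same as conditioning on
$\Omega=(P\eps,\|r\|^2)$. Let $G=\{\|r\|^2>n\sigma^2/2\}$. Since
$\|r\|\ge\|\eps\|-\|\delta\|$, Chebyshev's inequality and \eqref{eq:basic} give
$\P(G^c)\le C\Delta$.

{\it An exact identity.} Fix a deterministic unit vector $v\in\cV$ with $v^T\one=0$.
Regard
\[
S=v^Th(\eps),\qquad w=v\circ\omega(\eps),\qquad
u=w-Pw-\frac{r^Tw}{\|r\|^2}\,r
\]
as functions of $\eps$. We have $Pu=0$ and $r^Tu=0$, and the gradient of $\|r\|^2$ is
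$2r$. So every smooth function of $\Omega$ has derivative zero along $u$.

Write $\cD u=\psi(\eps)^Tu-\mathrm{div}\,u$. Let $g$ be continuously differentiable,
with $g$ and $g'$ bounded. Let $\chi$ be smooth with compact support in
$\cV\times(0,\infty)$. The vector field $\chi(\Omega)g(S)u\prod_if(\eps_i)$ has
compact support and integrable weak derivatives, so its divergence integrates to
zero. That is,
\[
\E\big[\chi(\Omega)\{g(S)\,\cD u-g'(S)\,u^T\nabla S\}\big]=0 .
\]
We show next that
\begin{equation}
\label{eq:R}
|\cD u-S|+|u^T\nabla S-s^2|\le R,\qquad\E[R\,1_G]\le C\Delta,
\end{equation}
for a random variable $R$ that does not depend on $v$. Since $\chi$ is arbitrary, it
will follow that, almost surely on $G$,
\begin{equation}
\label{eq:stein}
\big|\E[Sg(S)-s^2g'(S)\mid\Omega]\big|
\le(\|g\|_\infty+\|g'\|_\infty)\,\E[R\mid\Omega].
\end{equation}

{\it Proof of \eqref{eq:R}.} We treat the three terms of $u$ in turn. By
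\eqref{eq:omega}, $\cD w=S$ and
\[
\cD(Pw)=\sum_iv_i\Big\{\omega(\eps_i)\sum_{j\ne i}P_{ij}\psi(\eps_j)
+\ell_ih(\eps_i)\Big\}.
\]
Since $v=Pv$, Lemma \ref{lem:moments} shows that $\sup_v|\cD(Pw)|$ has $L^2$ norm at
most $C\Delta^2$. For the third term, direct differentiation gives
\begin{equation}
\label{eq:third}
\cD\Big(\frac{r^Tw}{\|r\|^2}r\Big)
=\frac{r^Tw}{\|r\|^2}\big\{\psi(\eps)^Tr-(n-d-1)\big\}
-\frac1{\|r\|^2}\sum_iv_ir_i^2\omega'(\eps_i).
\end{equation}
Let $\xi_i$ be $\eps_i\omega(\eps_i)$ minus its mean. Because $v^T\one=0$,
\begin{equation}
\label{eq:rw}
|r^Tw|\le\|P\xi\|+\|\delta\|_4\|\omega(\eps)\|_4 ,
\end{equation}
and the right side has $L^2$ norm at most $Cn^{1/4}\Delta$. The expression in braces
in \eqref{eq:third} equals
\[
\sum_i\{\eps_i\psi(\eps_i)-1\}-\psi(\eps)^T\delta+d+1,
\]
which has $L^2$ norm at most $Cn^{3/4}\Delta$ by \eqref{eq:basic}. The last sum in
\eqref{eq:third} is at most $\Delta\|r\|_4^2\|\omega'(\eps)\|$ in absolute value, and
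this has expectation at most $Cn\Delta$. Hence on $G$, the absolute value of
\eqref{eq:third} is bounded, for all $v$, by a variable with expectation at most
$C\Delta$.

Finally, $\nabla S=v\circ h'(\eps)$ has norm at most $C$. Therefore
\[
|u^T\nabla S-s^2|\le\big\|P\,\diag\big((\omega h'-s^2)(\eps)\big)P\big\|_\op
+C\|P\,\diag(\omega(\eps))P\|_\op+C\frac{|r^Tw|}{\|r\|}.
\]
Both diagonal matrices have centered entries, by \eqref{eq:omega}. Lemma
\ref{lem:moments} and \eqref{eq:rw} now give \eqref{eq:R}.

{\it Conclusion.} Let $Z\sim N(0,1)$. For continuous $k:\R\to[0,1]$, the equation
$g'(x)-xg(x)=k(x)-\E k(Z)$ has a continuously differentiable solution with
$|g|,|g'|\le2$ \citep[Lemma 2.4]{chen2011}. Rescale this solution by $s$, which lies
in $[c,1]$, and insert it in \eqref{eq:stein}. We do so for a countable family of
functions $k$ that approximate the indicators of half-lines, and for a countable
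dense set of vectors $v$. Almost surely on $G$, a regular conditional law given
$\Omega$ then satisfies
\[
\sup_x\big|\P(v^Th(\eps)/s\le x\mid\Omega)-\Phi(x)\big|\le C\,\E[R\mid\Omega]
\]
for all $v$ in the dense set. The bound is preserved under weak limits, so it holds
for all unit $v\in\cV$ orthogonal to $\one$ simultaneously. As $U$ is independent of
$\eps$, we may substitute $v=v(\Omega,U)$ and take expectations. \qed

\subsection{Proof of Theorem \ref{thm:pivot}}
\label{app:pivot}

Let $S=v^Th(\eps)$, let $N=v^T\varphi(r)+\hat D\,v^T\eps$ be the numerator of
$T(v^T\theta)$, and put $\xi_i=\varphi'(\eps_i)-\E\varphi'$. Expand
$\varphi(r)=\varphi(\eps-\delta)$ to first order, and use $v^T\one=0$ and
$v^T\delta=v^T\eps$. This gives
\begin{equation}
\label{eq:NS}
|N-S|\le|\hat D-D|\,\|P\eps\|+\|P(\xi\circ\delta)\|+\|\delta\|_4^2 .
\end{equation}
We have
\[
\xi_i\delta_i=\xi_i\sum_{j\ne i}P_{ij}\eps_j+\ell_i\xi_i\eps_i-\xi_i\theta_i^\perp .
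\]
By Lemma \ref{lem:moments},
$\E\|P(\xi\circ\delta)\|^2\le C\Delta^4+C\sum_i\ell_i(\theta_i^\perp)^2\le C\Delta^4$.
So the last two terms of \eqref{eq:NS} have expectation at most $C\Delta^2$.

Let $g$ range over the five functions $\varphi,\varphi^2,\varphi',x\varphi,x^2$, and set
\[
Q=\frac{\|\delta\|}{\sqrt n}+\sum_g\Big|\frac1n\sum_ig(\eps_i)-\E g\Big| .
\]
By \eqref{eq:basic}, $Q$ has $L^2$ norm at most $Cn^{-1/4}\Delta$. Each $g$ satisfies
$|g(x)-g(y)|\le C(1+|x|+|y|)|x-y|$. By the Cauchy--Schwarz inequality,
$|\langle g\rangle-\E g|\le CQ$ on the event $\{Q\le c\}$. As $\sigma^2$ and $s^2$
are bounded below, for $c$ small enough we also have
\begin{equation}
\label{eq:consistent}
|\hat D-D|+|\hat s-s|\le CQ\quad\text{and}\quad\hat s\ge s/2\qquad\text{on }\{Q\le c\}.
\end{equation}
Both $\|P\eps\|$ and $|S|\le\|Ph(\eps)\|$ have $L^2$ norm at most
$C\sqrt d\le Cn^{1/4}\Delta$. Combining these bounds,
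\[
\E\big[\,|N/\hat s-S/s|\,1\{Q\le c\}\big]\le C\Delta^2,\qquad\P(Q>c)\le C\Delta .
\]
Markov's inequality gives $\P(|N/\hat s-S/s|>\Delta)\le C\Delta$. Replacing $S/s$ by
$N/\hat s$ increases the conditional Kolmogorov distance to $\Phi$ by at most
$\Delta+\P(|N/\hat s-S/s|>\Delta\mid\cF)$. The result follows from Lemma
\ref{lem:clt}. \qed

\subsection{Proof of Theorem \ref{thm:length}}

Let $h_j$ and $D_j$ be given by \eqref{eq:h} with $\varphi=\varphi_j$. Since $f>0$,
the functions $1,x,\varphi_1,\ldots,\varphi_q$ are linearly independent in $L^2(f)$.
Thus $\Sigma=(\E h_jh_k)_{j,k\le q}$ is positive definite. Put
\[
D_{(q)}=(D_1,\ldots,D_q)^T,\qquad\gamma=\Sigma^{-1}D_{(q)},\qquad
J_q=\gamma^TD_{(q)} .
\]
By \eqref{eq:DJ}, $J_q$ is the squared norm of the projection of $\tilde\psi$ onto the
span of $h_1,\ldots,h_q$. If $g\in L^2(f)$ is orthogonal to every $\varphi_j$, then the
Fourier transform of $gf$ vanishes on a dense set, and so $g=0$. The $h_j$ therefore
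span a dense subspace of the orthogonal complement of $\{1,x\}$. That complement
contains $\tilde\psi$, so $J_q\uparrow J$.

The pivot is unchanged when $\varphi$ is multiplied by a positive constant. Hence
Theorem \ref{thm:pivot} and \eqref{eq:consistent} apply to each fixed nonzero linear
combination of $\varphi_1,\ldots,\varphi_q$, with a suitable $B$. It follows that
$\hat\gamma\to\gamma$ in probability, and that the numerator $N_j$ of $T(v^T\theta)$
for $\varphi_j$ is $O_\P(1)$. The numerator is linear in $\varphi$, so for the
estimated function it equals
\[
\sum_j\hat\gamma_jN_j=\sum_j\gamma_jN_j+o_\P(1).
\]
For this function, $\hat D$ and $\hat s^2$ both equal $\hat\gamma^T\hat D_{(q)}$, which
tends to $J_q$ in probability. This gives the length. Theorem \ref{thm:pivot} for
$\varphi=\sum_j\gamma_j\varphi_j$ gives \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

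Rescale so that $\sigma=1$. We bound the infimum over $\theta$ by an average over a
prior. Fix $t>0$, an integer $M$, and $R>0$, and let
$\Gamma=\{R+t,R+2t,\ldots,R+Mt\}$. Let $u_1,\ldots,u_N$ be i.i.d.\ on $\Gamma$, with
probabilities proportional to $e^{u^2/2}$. The number $N$ is chosen below and does not
depend on $n$. Write $\pi$ for their joint law, and set
\[
\theta(u)=\sum_{j\le N}(n-u_j)X_j .
\]
On $\{\hat\jmath\le N\}$, estimating the target is the same as estimating
$u_{\hat\jmath}$.

{\it Passage to a normal limit.} We use the following standard fact
\citep[Section VI.2]{hajek1967}. If $I<\infty$ and the vectors $a\in\R^n$ satisfy
$a^T\one=0$, $\|a\|=O(1)$, and $\max_i|a_i|\to0$, then
\[
\sum_i\log\frac{f(\eps_i-a_i)}{f(\eps_i)}=a^T\psi(\eps)-\frac I2\|a\|^2+o_\P(1).
\]
Work under $\theta(0)$, and let $\Lambda_n(u)$ be the likelihood ratio of $\theta(u)$.
By the Lindeberg theorem, the variables $X_j^T\eps$ and $X_j^T\tilde\psi(\eps)$,
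$j\le N$, converge jointly to independent variables $Z_j\sim N(0,1)$ and
$V_j\sim N(0,J)$. With probability tending to one, $\hat\jmath$ maximizes $X_j^T\eps$
over $j\le N$. So $\hat\jmath$ and the ratios $\Lambda_n(u)$, $u\in\Gamma^N$, converge
jointly in distribution to $j^*=\arg\max_jZ_j$ and
\[
\Lambda(u)=\prod_{j\le N}\exp(-u_jZ_j-u_j^2/2)\,\exp(-u_jV_j-Ju_j^2/2).
\]
Since $\E\Lambda_n(u)=\E\Lambda(u)=1$, the ratios are uniformly integrable. The prior
probability that $\hat\mu$ is within $w$ of its target is therefore at most
\[
\E\Big[1\{\hat\jmath\le N\}\max_{a\in\R}\sum_u\pi(u)\Lambda_n(u)
1\{|u_{\hat\jmath}-a|\le w\}\Big]+o(1).
\]
This converges to the best probability of estimating $u_{j^*}$ to within $w$ in the
model where $u\sim\pi$ and, given $u$, we observe independent $Z_j\sim N(-u_j,1)$ and
$V_j\sim N(-Ju_j,J)$.

{\it The limit problem.} In this model, take $N=\lceil1/\P(Z_1>0)\rceil$, and let
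$R\to\infty$ with $t$ and $M$ fixed. For each $c>0$, the decay of the normal tail gives
$N\P(Z_1>c)\to0$ and $N\P(Z_1>-c)\to\infty$. Hence $Z_{j^*}\to0$ in probability. Given
$Z_1,\ldots,Z_N$, the $u_j$ are independent, and $u_{j^*}$ has probabilities
proportional to $e^{-uZ_{j^*}}$ on $\Gamma$. This law approaches the uniform law on
$\Gamma$ in total variation. Up to an error that vanishes as $R\to\infty$, we are thus
estimating a uniform $u\in\Gamma$ from one observation $V\sim N(-Ju,J)$.

If $J=0$, the success probability is at most $(2w/t+1)/M$, and we let $M\to\infty$.
If $J>0$, let $p$ be the $N(0,1/J)$ density, so that $-V/J$ has density $p(\cdot-u)$
given $u$. As $p$ is symmetric and unimodal, for all $a$ and $x$,
\[
\sum_{u\in\Gamma:\,|u-a|\le w}t\,p(x-u)\le2\Phi(w\sqrt J)-1+2tp(0).
\]
Averaging over $x\in[R,R+Mt]$ shows that the success probability is at most
\[
2\Phi(w\sqrt J)-1+2tp(0)+\P\big(-V/J\notin[R,R+Mt]\big).
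\]
The last term does not depend on $R$, and tends to zero as $M\to\infty$. Finally let
$t\to0$. \qed

\subsection{Proof of Theorem \ref{thm:highdim}}
\label{app:highdim}

Put $\rho=n^{-\eta/2}$. By the choice of $m$,
\[
n\rho^{m+1}\le\rho,\qquad\sqrt n\rho^{m-1}\le1 .
\]
Constants may now depend on $f$, $m$, and $q$. We write $A_n\prec b_n$ if, for all
$c,K>0$, we have $\P(|A_n|>n^cb_n)\le n^{-K}$ for large $n$, uniformly over any
deterministic vectors in the statement. For example, $\max_i|\eps_i|\prec1$. By
Rosenthal's inequality, $a^T\xi\prec\|a\|$ for deterministic $a$ and i.i.d.\ centered
$\xi_i$ with all moments bounded.

Let $O\in\R^{n\times d}$ have orthonormal columns that span $\cV$. Its rows $o_i$
satisfy $\|o_i\|\le\rho$. For a set $F$ of observations, write $O_F$ for the
corresponding rows, $G_F=O_F^TO_F$, and $W_F=O_F^T\eps_F$. Then
$L_Fy=OG_F^{-1}O_F^Ty_F$.

The matrix Bernstein inequality \citep[Theorem 1.4]{tropp2012} states that independent
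centered symmetric $d\times d$ matrices $A_i$ with $\|A_i\|_\op\le a$ and
$\|\sum_i\E A_i^2\|_\op\le b$ satisfy
$\P(\|\sum_iA_i\|_\op\ge x)\le2d\exp\{-x^2/(2b+2ax/3)\}$. For independent, centered,
uniformly bounded $\xi_i$, it gives
\begin{equation}
\label{eq:bernstein}
\Big\|\sum_i\xi_io_io_i^T\Big\|_\op\prec\rho .
\end{equation}

{\it Step 1: the folds.} Each fold contains $m+2$ disjoint blocks. Assign the
observations independently, placing each in any given block with probability
$1/\log n$, and put all unassigned observations in the main fold. By
\eqref{eq:bernstein}, with probability tending to one, every block $Q$ has
$\|(\log n)G_Q-I_d\|_\op\le1/2$. Fix a partition with this property. Then
$\|L_F\|_\op\prec1$ for every fold, and $\|G_F-I_d\|_\op\to0$ for the main fold. Since
$\one\in\cV$, every fold has at least $n/(2\log n)$ observations.

{\it Step 2: an expansion.} Call an estimator {\it accurate} if its error
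$\delta\in\cV$ satisfies $a^T\delta\prec\|Pa\|$ for deterministic $a$. Taking $a=e_i$
gives $\|\delta\|_\infty\prec\rho$. Estimators of level $0$ are accurate.

Suppose $\hat\theta_0,\ldots,\hat\theta_m$ are accurate, and that their errors
$\delta_0,\ldots,\delta_m$ and $\eps_F$ are independent. Let the derivatives of $g$ have
polynomial growth. In \eqref{eq:taylor}, use the componentwise identity
\[
\prod_{k=1}^j(\delta_0-\delta_k)=\delta_0^j
-\sum_{k=1}^j\delta_k\,\delta_0^{j-k}\prod_{l=1}^{k-1}(\delta_0-\delta_l).
\]
The terms $\delta_0^j$ produce the Taylor polynomial of $g(\eps)$ about
$\eps-\delta_0$. Thus, on the coordinates in $F$,
\begin{equation}
\label{eq:expand}
\cT g=g(\eps)-g'(\eps-\delta_0)\circ\delta_1+\sum_{k=1}^mc_k\circ\delta_k+e,
\qquad\|c_k\|_\infty\prec\rho,\quad\|e\|_\infty\prec\rho^{m+1}.
\end{equation}
Here $c_k$ collects the terms with $j\ge2$, and it depends only on
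$\eps_F,\delta_0,\ldots,\delta_{k-1}$.

{\it Step 3: calibration.} As $J^{(m)}>0$, the functions $1,x,\ldots,x^m,\psi$ are
linearly independent in $L^2(f)$. The constraints \eqref{eq:constraints} prescribe the
inner products of $h$ with these functions. Let $H_q$ be the Gram matrix of their
projections onto the span of $\varphi_0,\ldots,\varphi_q$. By density, $H_q$ converges
to their own Gram matrix, so it is invertible for large $q$. The program then has a
unique solution, and both the solution and the value depend smoothly on the
expectations involved. The value $s_q^2=\E h^2$ is the last diagonal entry of
$H_q^{-1}$, and it decreases to $1/J^{(m)}$.

Average \eqref{eq:expand} over the calibration fold. The coefficient of each
$\delta_k$ is independent of $\delta_k$ and has norm $\prec n^{-1/2}$. So each
expectation is estimated with error $\prec n^{-1/2}$. It follows that $\hat s\to s_q$ in
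probability and that, for some sequence $c_n\to0$,
\[
\|\hat\gamma-\gamma\|\le n^{-1/2+c_n}
\]
with probability tending to one. From now on we condition on all folds used in
calibration, and treat $\hat\gamma$ as an arbitrary deterministic sequence obeying this
bound.

{\it Step 4: independence within a fold.} For a fold $F$, let $\cG_F$ be generated by
$W_F$, $U$, and the errors outside $F$. Let $a\in\R^F$ be $\cG_F$-measurable with
$\|a\|\le2$. We claim that
\begin{equation}
\label{eq:indep}
a^Th(\eps_F)=O_\P(1),\qquad
\E\,\Big|\E\Big[\prod_{i\in F}\{1+\mathrm ixa_ih(\eps_i)\}\,\Big|\,\cG_F\Big]-1\Big|\to0
\quad\text{for each }x\in\R .
\end{equation}

Let $H=2\|h\|_\infty$. Given everything else, draw independent labels
$\zeta_i\in\{-H,H\}$, $i\in F$, with conditional means $h(\eps_i)$. Marginally, the
labels are i.i.d.\ and symmetric. Given the labels, the errors are independent with
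densities $f_\pm=f\cdot(1\pm h/H)$. These densities have finite Fisher information, and
by \eqref{eq:constraints} they have the same first $m$ moments as $f$.

Fix the labels, and replace the densities $f_\pm$ by $f$ one coordinate at a time.
Consider the step for coordinate $i$, and a block $Q\subset F$ that does not contain
$i$. Translating $\eps_Q$ in the direction $y=O_QG_Q^{-1}o_i$ translates $W_Q$ in the
direction $o_i$. The coordinates have bounded Fisher information, so the derivative of
the density of $\eps_Q$ along $y$ has $L^1$ norm at most
$C\|y\|\le C\rho\sqrt{\log n}$. The same bound then holds for the derivative of the
density of $W_Q$ along $o_i$.

There are at least $m+1$ such blocks, and the density of $W_F-o_i\eps_i$ is a
convolution that includes theirs. Its derivative of order $m+1$ along $o_i$ therefore
has $L^1$ norm at most $(C\rho\sqrt{\log n})^{m+1}$. By Taylor's theorem and the
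matching of moments, this step changes the law of $W_F$ by at most
$C(\rho\sqrt{\log n})^{m+1}$ in total variation. The sum over all $i$ tends to zero,
uniformly over the labels. Hence the joint law of $(W_F,\zeta)$ is within $o(1)$ in
total variation of the product of its marginals.

It follows that $a^T\zeta=O_\P(1)$. Also $a^T(\zeta-h(\eps_F))=O_\P(1)$, by Chebyshev's
inequality given $(\eps,U)$. This proves the first claim. For the second, the product
in \eqref{eq:indep} is the conditional expectation of
$\prod_i(1+\mathrm ixa_i\zeta_i)$ given $(\eps,U)$. The latter product is bounded by
$e^{2x^2H^2}$, and it would have conditional mean one given $\cG_F$ if $\zeta$ were
independent of $\cG_F$.

{\it Step 5: the recursion.} Suppose the estimators entering \eqref{eq:recursion} are
accurate. Since $L_F\delta_1=\delta_1$, \eqref{eq:expand} shows that the new error is
\begin{equation}
\label{eq:step}
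\delta=L_F\hat h(\eps)+\sum_{k=1}^mB_k\delta_k+L_Fe,\qquad\|L_Fe\|\prec\rho .
\end{equation}
The linear maps $B_k:\cV\to\cV$ are
\[
B_1=L_F\,\diag\big(\one-\hat h'(\eps-\delta_0)+c_1\big),\qquad
B_k=L_F\,\diag(c_k),\quad k\ge2 .
\]
We have $1-\hat h'(\eps_i-\delta_{0,i})=\E h'-h'(\eps_i)$, up to an error $\prec\rho$. So
\eqref{eq:bernstein} gives $\|B_k\|_\op\prec\rho$ for all $k$. Moreover, $B_k$ does not
involve the folds used by $\hat\theta_k$. Finally, $h$ is bounded and centered, and
$\|(\hat h-h)(\eps)\|\prec1$. Thus the new estimator is accurate. By induction, so is
every estimator in the recursion.

We now allow the direction to depend on the data. For an estimator of level $t$, let
$\cG$ be generated by $U$, the sums $W_F$ over the folds that it uses, and all errors
outside those folds. We claim that, for every $\cG$-measurable $a\in\cV$ with
$\|a\|\le1$ and every $c>0$, its error satisfies
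\begin{equation}
\label{eq:adaptive}
a^T\delta=O_\P\big(n^c(1+\sqrt n\rho^t)\big).
\end{equation}
For $t=0$ this follows from $\|\delta\|\prec\sqrt n$. For $t\ge1$, use
\eqref{eq:step}. Since $\cG\subset\cG_F$, the first part of \eqref{eq:indep} and the
bound $\|(\hat h-h)(\eps)\|\prec1$ give $a^TL_F\hat h(\eps)=O_\P(n^c)$. Let $B_k^*$ be
the adjoint of $B_k$ on $\cV$. The vector $B_k^*a$ has norm $\prec\rho$, and it is
measurable with respect to the $\sigma$-field attached to $\hat\theta_k$. The claim at
level $t-1$ gives
\[
a^TB_k\delta_k=O_\P\big(n^c\rho(1+\sqrt n\rho^{t-1})\big),
\]
which proves \eqref{eq:adaptive}.

{\it Step 6: the last level.} Take $t=m$, with $F$ the main fold. The selected contrast
$v$ is $\cG$-measurable, because $X^TY$ is. As $\sqrt n\rho^{m-1}\le1$, the last display
gives $v^TB_k\delta_k=o_\P(1)$. Since $v^TL_F\one=v^T\one=0$,
\[
|v^TL_F(\hat h-h)(\eps)|\le\sum_{j=0}^q|\hat\gamma_j-\gamma_j|\,
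\|L_F(\varphi_j-\E\varphi_j)(\eps)\|\prec\sqrt{d/n}\le\rho .
\]
Hence
\[
v^T(\hat\theta-\theta)=a^Th(\eps_F)+o_\P(1),\qquad a=O_FG_F^{-1}O^Tv .
\]
Here $\|a\|\to1$ and $\|a\|_\infty\le2\rho$ for large $n$. By \eqref{eq:bernstein},
$\sum_ia_i^2h(\eps_i)^2\to s_q^2$ in probability. Following \citet{mcleish1974}, we write
\[
\prod_{i\in F}\{1+\mathrm ixa_ih(\eps_i)\}
=\exp\Big\{\mathrm ix\,a^Th(\eps_F)+\frac{x^2}2\sum_{i\in F}a_i^2h(\eps_i)^2+O(\rho)\Big\}.
\]
The second part of \eqref{eq:indep} now shows that, for each $x$, the conditional
characteristic function of $a^Th(\eps_F)$ given $\cG_F$ converges to $e^{-x^2s_q^2/2}$
in $L^1$. By L\'evy's continuity theorem along almost surely convergent subsequences, the
conditional Kolmogorov distance between $v^T(\hat\theta-\theta)/\hat s$ and $N(0,1)$
tends to zero in probability, and hence in mean. By Jensen's inequality, the same is true
when we condition only on $(X^TY,U)$. \qed

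\end{document}
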